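\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\RE{\mathbb R}
\def\ZE{\mathbb Z}
\def\E{\mathbb E}
\def\HH{\mathcal H}
\def\D{\mathcal D}
\def\A{\mathcal A}
\def\G{\mathcal G}
\def\EE{\mathcal E}
\def\sH{\mathsf H}
\def\sR{\mathsf R}
\def\sT{\mathsf T}
\def\reg{\mathrm{reg}}
\def\id{\mathrm{id}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[A Lamb model in a closed cavity]{Ergodicity of a nonlinear Lamb model in a closed cavity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the wave equation in a three dimensional box with reflecting walls, coupled to one nonlinear degree of freedom carried by a thin ring. The system is Hamiltonian, with no noise, no damping and no opening through which waves can leave. For a dense $G_\delta$ set of shapes of the box and of the ring, we prove that the Gibbs measure is ergodic, and in fact weakly mixing, if and only if the potential of the nonlinear element is not quadratic. This holds at every temperature and for every confining potential whose second derivative is bounded and analytic in a strip. The proof shows that, over long finite times, the high frequency modes of the cavity supply the incoming and outgoing waves of Lax-Phillips theory. Poisson brackets then carry the resulting information down to all frequencies.
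\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that Lamb's mechanism for irreversibility in a conservative system still works when the wave field is enclosed in a bounded cavity, provided the temperature is positive and the system coupled to the field is nonlinear.

To describe the model, let $\Omega=(0,L_1)\times(0,L_2)\times(0,L_3)$ and let $\Delta$ be the Dirichlet laplacian in $\Omega$. Let $\gamma\subset\Omega$ be a horizontal circle with radius $r_0$ and centre $(\theta_1L_1,\theta_2L_2,\theta_3L_3)$. We call the seven numbers $(L_i,\theta_i,r_0)$ the {\it configuration}. Denote by $\rho$ the arc length measure on $\gamma$ divided by $\sqrt{r_0}$, and put $\G=(-\Delta)^{-1}\rho$. The field is allowed a singularity on the ring,
$$
\phi=\phi_\reg+y\,\G\,,\qquad y\in\RE\,,
$$
and the charge $y$ is tied to the regular part by a boundary condition:
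\begin{equation}\label{model}
\ddot\phi=\Delta\phi_\reg=\Delta\phi+y\rho\,,\qquad \rho(\phi_\reg)=V'(y)\,.
\end{equation}
The Hamiltonian is
$$
H=\frac12\|\dot\phi\|_2^2+\frac12\|\nabla\phi_\reg\|_2^2+V(y)\,.
$$
The Gibbs measure $\mu_\beta\propto e^{-\beta H}$ is therefore a product: $\dot\phi$ is a white noise, $\phi_\reg$ is a Gaussian free field, and $y$ has density proportional to $e^{-\beta V}$. We assume throughout that
\begin{equation}\label{V}
\begin{gathered}
V(y)\ge c\,y^2-C\quad\text{for some $c>0$, and}\\
V''\ \text{is bounded and holomorphic in a strip around $\RE$.}
\end{gathered}
\end{equation}
The Josephson potential $y^2-a\cos y$ and the wells $y^2+ae^{-y^2}$ and $y^2-a\sqrt{1+y^2}$ are examples, for every $a\in\RE$.

The prototype of such systems is Lamb's oscillator attached to a semi-infinite string \cite{L}. Bertini, Noja and Posilicano \cite{BNP} realized that model and its generalizations as rank one singular perturbations. They gave the Hamiltonian structure and computed the Lax-Phillips scattering. For quadratic $V$ the system (\ref{model}) is a perturbation of the same kind. The nonlinear boundary condition and the form of the energy are those used for a point source in \cite{NP} and \cite{BNP1}; for singular perturbations on curves see \cite{EK}.

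In the Lamb model, relaxation is caused by the escape of waves to infinity. At zero temperature it persists for anharmonic oscillators \cite{K}. At positive temperature the field acts as a heat bath \cite{FKM}, and Jak\v si\'c and Pillet \cite{JP} used its Lax-Phillips structure to prove mixing for a large class of nonlinear systems. Their theorem is the closest predecessor of ours. It requires a reservoir with continuous spectrum.

In a cavity the spectrum is discrete and the linear dynamics is almost periodic. Whether a small piece of matter can nevertheless bring the enclosed radiation to equilibrium is a question which goes back to Planck and Jeans. It has been studied numerically, for one dimensional cavities, since \cite{BCL}; see \cite{BG}, \cite{BCG}, \cite{WCB}. On the mathematical side, Gibbs measures are known to be invariant for many Hamiltonian field equations on compact domains (see \cite{LRS}, \cite{MV}, \cite{B}, \cite{BDNY}), and McKean and Vaninsky conjectured ergodicity for non-integrable wave equations on the circle (see \cite{M}). The proofs of ergodicity that we know need either infinite volume, as in \cite{M} and \cite{JP}, or added damping and noise, as in \cite{T}. We know of no published proof for an isolated Hamiltonian wave equation in a bounded domain.

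Our main result (see Theorems \ref{generic} and \ref{main}) is the following.
\begin{quote}
{\it There is a dense $G_\delta$ set of configurations for which, for every $\beta>0$ and every $V$ satisfying (\ref{V}), the flow of (\ref{model}) is ergodic for $\mu_\beta$ if and only if $V$ is not a quadratic polynomial. In that case it is weakly mixing.}
\end{quote}
The nonlinearity may be arbitrarily weak or strong, and the set of configurations depends neither on $V$ nor on $\beta$.

The proof rests on a comparison of two time scales. Near a high frequency $N$ the modes of the cavity are so dense that they imitate a semi-infinite string for a time $N^{1+\varepsilon}$. The ring has a logarithmic impedance, so the beats between these modes, rectified by the nonlinearity, act on the slow variables within a time of order $N$, up to logarithms. Thus there is time for the high modes to serve as a heat bath.

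Sections 2 and 3 contain the linear theory, the nonlinear flow and its Poisson structure, which we write in the form of Peierls \cite{Pe}. In Section 4 the required density of modes is derived from Duke's theorem on lattice points on spheres. In Section 5 we construct incoming and outgoing waves. We deduce that every eigenfunction of the flow almost Poisson commutes with the high frequency part of $y(t)$ (see Theorem \ref{almost}). This step adapts the forward and backward martingale decomposition of Lyons and Zheng \cite{LZ}. In Section 6 we take brackets, as in H\"ormander's theory, and obtain exact commutation with $e^{i\eta y(t)}$. Ergodicity follows in Section 7.

\section{Singular perturbations of the cavity dynamics}

Let $e_n$ be the normalized product eigenfunctions of $-\Delta$, with eigenvalues $\omega_n^2$, and put $c_n=\rho(e_n)$. Since $H^2(\Omega)\subset C(\overline\Omega)$, the function $\G=\sum c_n\omega_n^{-2}e_n$ is in $L^2(\Omega)$. A configuration is {\it nondegenerate} if the $\omega_n$ are distinct and no $c_n$ vanishes.

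We denote Laplace transforms by a tilde and put $\hat f(\omega)=\int e^{-i\omega t}f(t)\,dt$. The impedance of the ring is
$$
Q(s):=\sum_n c_n^2\left(\frac1{\omega_n^2}-\frac1{s^2+\omega_n^2}\right)\,.
$$

\begin{lemma}\label{imp}
There are $c\in\RE$ and a real function $q$ with $e^{-t}q\in L^1(\RE_+)$ such that $Q(s)=\log(1+s)+c+\tilde q(s)$ for $\mathrm{Re}\,s\ge1$.
\end{lemma}

\begin{proof}
$Q(s)$ is the integral with respect to $\rho\otimes\rho$ of the difference of two Green functions. The free space parts contribute
$$
\iint\frac{1-e^{-s|x-x'|}}{4\pi|x-x'|}\,d\rho\,d\rho
=\int_0^{2r_0}\frac{1-e^{-st}}{t\sqrt{1-t^2/4r_0^2}}\,dt\,.
$$
This has the stated form because $\log(1+s)=\int_0^\infty(1-e^{-st})e^{-t}t^{-1}dt$. The regular part of the static Green function contributes a constant.

By the method of images, what remains is a sum of terms
$$
\pm\iint \frac{e^{-s|x-gx'|}}{4\pi|x-gx'|}\,d\rho\,d\rho
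$$
over the elements $g\ne1$ of the reflection group of $\Omega$. Each distance $|x-gx'|$ is a positive, nonconstant, analytic function on $\gamma\times\gamma$, so its distribution is absolutely continuous. There are $O(1+t^3)$ images within distance $t$, and the claim follows.
\end{proof}

In particular $\sum c_n^2\omega_n^{-2}=\infty$. Thus $\G\notin H^1_0(\Omega)$, and the decomposition $\phi=\phi_\reg+y\G$ with $\phi_\reg\in H_0^1(\Omega)$ is unique.

Fix $\alpha>0$. The form $\|\nabla\phi_\reg\|_2^2+\alpha y^2$ is positive and closed, and its domain is compactly embedded in $L^2(\Omega)$. The corresponding self-adjoint operator is $\phi\mapsto-\Delta\phi_\reg$, on the domain
$$
\phi_\reg\in H^2(\Omega)\cap H^1_0(\Omega)\,,\qquad\rho(\phi_\reg)=\alpha y\,.
$$
Its wave group $U_t=e^{tA}$ is orthogonal on the real Hilbert space $\HH$ of the triples $h=(\phi_\reg,y,\dot\phi)$, with
$$
\|h\|^2=\sum\omega_n^2x_n^2+\alpha y^2+\sum v_n^2\,,\qquad
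\phi_\reg=\sum x_ne_n\,,\quad\dot\phi=\sum v_ne_n\,.
$$
The generator $A$ has compact resolvent and trivial kernel. We put
$$
w:=(0,1/\alpha,0)\,,\qquad K(t):=\la w,U_tw\ra\,.
$$
Then $\la w,h\ra=y$, and $K$ is even.

Suppose that $h=(\phi_\reg,0,\dot\phi)$ involves finitely many $e_n$. We denote by $h(t)$ its evolution under the {\it uncoupled} Dirichlet wave equation, and by
$$
f_h(t):=\sum c_n\left(x_n\cos\omega_nt+v_n\omega_n^{-1}\sin\omega_nt\right)
$$
the trace of that free wave on the ring.

\begin{theorem}\label{linear}
1. $K$ is locally absolutely continuous, $-K'$ has Laplace transform $(\alpha+Q)^{-1}$, and $\int_0^\infty e^{-\lambda t}|K'(t)|\,dt\to0$ as $\lambda\to\infty$.

\noindent 2. For $h$ as above and $t\ge0$,
$$\la w,U_th\ra=-\int_0^tK'(t-s)f_h(s)\,ds\,.$$

\noindent 3. If the configuration is nondegenerate, $h\in\HH$, and $\la w,U_th\ra=0$ for all $t\ge0$, then $h=0$.
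\end{theorem}

\begin{proof}
Let $y(t)=\la w,U_th\ra$. Take the Laplace transform of $\ddot\phi=\Delta\phi_\reg$ mode by mode, and insert the result into $\rho(\tilde\phi_\reg)=\alpha\tilde y$. This gives
\begin{equation}\label{laplace}
(\alpha+Q(s))\,\tilde y(s)=\frac{Q(s)}s\,y(0)+\sum_nc_n\frac{sx_n+v_n}{s^2+\omega_n^2}\,.
\end{equation}
Part 3 follows by taking residues. For $h=w$ we get $K(0)-s\tilde K(s)=(\alpha+Q(s))^{-1}$.

Put $\ell=\log(1+\lambda)$. The function
$$
\frac1{\log(1+\lambda+s)}=\int_0^\infty e^{-\ell u}\Big(1+\frac s{1+\lambda}\Big)^{-u}du
$$
is the Laplace transform of a mixture of Gamma densities of total mass $1/\ell$. By Lemma \ref{imp} and a Neumann series, for large $\lambda$ the function $(\alpha+Q(\lambda+s))^{-1}$ is the transform of an $L^1$ function of norm $O(1/\ell)$. This proves 1, and 2 follows from (\ref{laplace}).
\end{proof}

On a bounded time interval $I$ we define, for real $b\in L^\infty(I)$,
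\begin{gather*}
G_0f(t):=-\int_{s\in I,\ s<t}K'(t-s)f(s)\,ds\,,\qquad P_0:=G_0-G_0^*\,,\\
\sR:=(1+bG_0)^{-1}\,,\qquad G:=G_0\sR=(1+G_0b)^{-1}G_0\,,\qquad P:=G-G^*\,.
\end{gather*}
Use the weight $e^{-\lambda t}$ with $\lambda$ large. Part 1 of the theorem then shows that $\sR$, $G$ and their adjoints are bounded on every $L^p(I)$, $1\le p\le\infty$, with norm at most $Ce^{C|I|}$. Here $C$ depends on $b$ only through a bound for $\|b\|_\infty$.

The operator $G$ is retarded and $G^*$ is advanced. Hence their matrix elements between functions supported in $I$ do not change when $I$ is enlarged. Since $P_0=(1+G_0^*b)G_0-G_0^*(1+bG_0)$, we have
\begin{equation}\label{P}
P=\sR^*P_0\sR\,.
\end{equation}

\begin{lemma}\label{symbol}
On $L^2(I)$ the operator $G_0$ is the compression of a bounded Fourier multiplier $g$. As $|\omega|\to\infty$,
$$
g(\omega)=\frac1{\log|\omega|}+O\Big(\frac1{\log^2|\omega|}\Big)\,,\qquad
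g(\omega)-\overline{g(\omega)}=\frac{-i\pi\,\mathrm{sgn}\,\omega+o(1)}{\log^2|\omega|}\,.
$$
Consequently, for all $\Lambda\ge2$,
\begin{align}
\|G_0u\|_2&\le C_I\left(\|u\|_2/\log\Lambda+\Lambda^{1/2}\|u\|_1\right)\,,\label{G0}\\
|\la u,P_0v\ra|&\le C_I\left(\|u\|_2\|v\|_2/\log^2\Lambda+\Lambda\|u\|_1\|v\|_1\right)\,.\label{P0}
\end{align}
\end{lemma}

\begin{proof}
Multiply the kernel of $G_0$ by a smooth cutoff equal to one on $I-I$. Its Fourier transform $g$ is the convolution of $(\alpha+Q(\lambda+i\omega))^{-1}$ with a Schwartz function of integral one. By Lemma \ref{imp} and the Riemann-Lebesgue lemma,
$$
Q(\lambda+i\omega)=\log|\omega|+\frac{i\pi}2\,\mathrm{sgn}\,\omega+c+o(1)\,.
$$
The asymptotics follow. For the inequalities, split the frequency integrals at $|\omega|=\Lambda$.
\end{proof}

\section{The nonlinear flow and its Poisson structure}

Multiplying all variables by $\sqrt\beta$ replaces $V$ by $\beta V(\cdot/\sqrt\beta)$. This preserves (\ref{V}), so we take $\beta=1$. We write
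$$
V(y)=\frac\alpha2\,y^2+W(y)\,,\qquad \alpha>0\,,\quad W\ \text{bounded from below}.
$$
When $V''$ is periodic we choose $\alpha$ to be its mean value, which is positive by (\ref{V}). We then translate $y$ so that $W$ itself is periodic. Such a translation does not change the form of (\ref{model}).

Let $\mu_0$ be the law of the standard Gaussian process $X(h)$, $h\in\HH$, realized on the sequence of its coordinates along the normal modes of $A$. The Gibbs measure is
$$
d\mu=\mathcal Z^{-1}e^{-W(X(w))}d\mu_0\,.
$$
The two measures are equivalent, and we write $\E$ and $\E_0$ for the expectations.

Put $\xi(t):=X(U_{-t}w)$. Since $W'$ is Lipschitz, Theorem \ref{linear} and the contraction principle give a unique solution of
\begin{equation}\label{volterra}
y(t)=\xi(t)+\int_0^tK'(t-s)W'(y(s))\,ds\,,\qquad t\in\RE\,.
\end{equation}
This holds both in $C(\RE;L^2(\mu_0))$ and, path by path, in $L^2_{\rm loc}(\RE)$. We define $X_t=\Phi_tX$ by
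\begin{equation}\label{flow}
X_t(h)=X(U_{-t}h)-\int_0^t\la w,U_{s-t}Ah\ra\,W'(y(s))\,ds
\end{equation}
for $h$ in the span of the normal modes.

\begin{theorem}\label{group}
The maps $\Phi_t$ form a flow which preserves $\mu$ and is reversed by $\dot\phi\mapsto-\dot\phi$. For each $t$ one has almost surely $y(t)=X_t(w)$, and (\ref{flow}) holds for all $h\in D(A)$.
\end{theorem}

\begin{proof}
Replace $w$ by $w_\Lambda=\chi(iA/\Lambda)w$, where $\chi\in C_c^\infty(\RE)$ is even and $\chi(0)=1$. On a finite dimensional spectral subspace of $A$, (\ref{volterra}) and (\ref{flow}) become
$$\dot X=A\big(X+W'(X(w_\Lambda))\,w_\Lambda\big)\,,$$
and on its complement the motion is linear. By Liouville's theorem this flow $\Phi^\Lambda_t$ preserves $\mu_\Lambda\propto e^{-W(X(w_\Lambda))}\mu_0$. Moreover $\mu_\Lambda\to\mu$ in total variation.

The kernel $K_\Lambda$ is the convolution of the bounded function $K$ with a Schwartz approximate identity. Hence $K_\Lambda'\to K'$ in $L^1_{\rm loc}$. Also $\xi_\Lambda(t)\to\xi(t)$ in $L^2(\mu_0)$, uniformly in $t$. The contraction estimate gives $y_\Lambda(t)\to y(t)$ in $L^2(\mu_0)$, locally uniformly in $t$. So each coordinate of $\Phi_t^\Lambda X$ converges in probability, and $\mu$ is invariant.

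Approximating by continuous cylinder functions and using invariance, we see that $\Theta_\Lambda\to\Theta$ in probability implies $\Theta_\Lambda\circ\Phi^\Lambda_t\to\Theta\circ\Phi_t$ in probability. This yields the group law and $y(t)=X_t(w)$. Reversibility passes to the limit, and (\ref{flow}) extends to $D(A)$ by density.
\end{proof}

\begin{remark}\label{modes}
Put $\phi_n=x_n+c_n\omega_n^{-2}y$. Applying (\ref{flow}) to the vectors $(0,0,e_n)$ and $(e_n,c_n/\alpha,0)$ of $D(A)$ gives
$$
\dot\phi_n=v_n\,,\qquad\dot v_n=-\omega_n^2\phi_n+c_ny\,,
$$
which is the first equation in (\ref{model}). By (\ref{laplace}), the Laplace transform of (\ref{volterra}) is that of $\rho(\phi_\reg)=V'(y)$. In particular the flow does not depend on the choice of $\alpha$.

For a free wave $h(t)$ with finitely many modes, the two mode equations show that $X_t(h(t))+y(t)f_h(t)$ has derivative $y(t)f_h'(t)$. Thus
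\begin{equation}\label{flux}
X_t(h(t))-X(h)=\int_0^ty\,f_h'\,ds-\big[\,y\,f_h\big]_0^t\,.
\end{equation}
This formula relates outgoing waves to incoming ones.
\end{remark}

We now describe the Poisson structure in terms of the stationary path $y$. From now on $G$, $\sR$ and $P$ are built with $b=W''(y(\cdot))$.

A {\it test functional} is a function $\Psi\in C^1(L^2(I))$, for some bounded interval $I$, such that $\Psi$ and $\nabla\Psi$ grow at most polynomially. It is {\it cylindrical} if it equals $\zeta(\la g_1,y\ra,\dots,\la g_n,y\ra)$ with $\zeta\in C_c^\infty(\RE^n)$ and $g_j\in L^\infty(I)$. A smooth function $\psi$ on $\RE$ is {\it admissible} if all its derivatives of positive order are bounded.

We put
$$\{\Psi_1,\Psi_2\}:=\la\nabla\Psi_2,P\nabla\Psi_1\ra\,.$$
For $a\in C_c^\infty(I)$ and admissible $\psi$ we define
\begin{equation}\label{D}
\D_{a,\psi}\Psi:=\big\la\nabla\Psi,P(a\,\psi'(y))\big\ra+\Psi\int a'(t)\psi(y(t))\,dt\,.
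\end{equation}
These expressions are extended bilinearly to complex valued functions. With $O=\int a\,\psi(y)\,dt$, the right hand side is $\{O,\Psi\}-\dot O\Psi$.

The identity $\E[F\,\D_{a,\psi}\Psi]=0$, for all $\Psi$, is a weak way of saying that a merely measurable function $F$ Poisson commutes with $O$. It is the classical KMS condition (see e.g. \cite{AS}) for the measure $F\mu$ and the observable $O$.

\begin{lemma}\label{jacobi}
For $j=1,2$ let $a_j\in C_c^\infty(\RE)$ and let $\psi_j$ be admissible. Put $a_j^t=a_j(\cdot-t)$ and
$$
O_j^t=\int a_j^t\,\psi_j(y)\,ds\,,\qquad\D_j^t=\D_{a_j^t,\psi_j}\,,\qquad B_t=\{O_1^t,O_2^t\}\,.
$$
Let $Z$ be cylindrical and $z=P\nabla Z$. Then $\D_j^tZ$ is a test functional and, for $\vartheta\in C_c^\infty(\RE)$,
\begin{equation}\label{comm}
\int\vartheta(t)\,[\D_1^t,\D_2^t]Z\,dt=\int\big(\vartheta'(t)\,ZB_t-\vartheta(t)\,\partial_zB_t\big)\,dt\,.
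\end{equation}
\end{lemma}

\begin{proof}
The derivative of $G$ in a direction $u$ is $-G\,W'''(y)u\,G$. Hence, for $f_2,f_3\in L^\infty(I)$, the functional $\la f_3,Gf_2\ra$ has gradient $-W'''(y)(G^*f_3)(Gf_2)$. This is bounded in $L^\infty(I)$ and depends continuously on $y$ in $L^2(I)$. So all the brackets which occur are test functionals.

We check the Jacobi identity for $O_1^t,O_2^t,Z$, whose gradients we call $f_1,f_2,f_3$. The terms containing Hessians cancel because $P^*=-P$. With $r_j=Gf_j$ and $s_j=G^*f_j$, the remaining terms are
$$
\sum_{\rm cyclic}\int W'''(y)\,(r_1-s_1)(s_2r_3-s_3r_2)=\int W'''(y)\det(r-s,s,r)=0\,.
$$
Therefore
$$
[\D_1^t,\D_2^t]Z=\{B_t,Z\}-Z\big(\{O_1^t,\partial_tO_2^t\}-\{O_2^t,\partial_tO_1^t\}\big)=-\partial_zB_t-Z\,\partial_tB_t\,.
$$
Integration by parts in $t$ gives (\ref{comm}).
\end{proof}

\section{Cavities with a dense spectrum}

We use the following quantitative form of the theorem of Duke and Golubeva-Fomenko (see \cite{Du}, \cite{DS} and, for this formulation, \cite{BRS}, sections 2 and 3). For $n\equiv3\pmod 8$ there are at least $n^{1/2-o(1)}$ points $j\in\ZE^3$ with $|j|^2=n$. Moreover there is $\eta_0>0$ such that the proportion of them with $j/\sqrt n$ in a spherical cap differs from the normalized area of the cap by $O(n^{-\eta_0})$, uniformly in the cap.

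We fix $\varepsilon=\min(\eta_0,1)/100$. A number $N$ is {\it good} for a configuration if
\begin{equation}\label{good}
\sum_{\omega_n\in\mathcal I}\frac{c_n^2}{\omega_n}\ge N^{-\varepsilon/2}\,|\mathcal I|
\end{equation}
for every interval $\mathcal I\subset[N^{1-4\varepsilon},N^{1+4\varepsilon}]$ of length $\sigma:=N^{-1-2\varepsilon}$.

\begin{theorem}\label{generic}
There is a dense $G_\delta$ set of configurations which are nondegenerate and have arbitrarily large good $N$.
\end{theorem}

\begin{proof}
Label the modes by $\nu\in\mathbb N^3$. By the mean value formula for the planar Helmholtz equation,
\begin{gather*}
\omega_\nu^2=\pi^2\sum_{i=1}^3\frac{\nu_i^2}{L_i^2}\,,\\
c_\nu=2\pi\sqrt{\frac{8r_0}{|\Omega|}}\;J_0\Big(\pi r_0\sqrt{\nu_1^2L_1^{-2}+\nu_2^2L_2^{-2}}\,\Big)\prod_{i=1}^3\sin\pi\nu_i\theta_i\,.
\end{gather*}
Nondegeneracy is the nonvanishing of countably many nontrivial analytic functions, so it holds on a dense $G_\delta$ set. By Baire's theorem it remains to show that, for each $N_0$, the configurations having a good $N\ge N_0$ contain a dense open set.

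Start from a configuration with $L_i=p_i/q$ and $\theta_i=u_i/2q$, where $q$ is an integer and $p_i,u_i$ are odd. Such configurations are dense, and the constants below may depend on the one chosen. For large $N$ put $\delta=N^{-2+9\varepsilon}$ and replace $L_3$ by $L_3(1+\delta)^{-1/2}$. We claim that, for the modified configuration, the sum in (\ref{good}) is at least $2N^{-\varepsilon/2}\sigma$ already on every interval
$$[\omega,\omega+\sigma/4]\subset[N^{1-4\varepsilon},N^{1+4\varepsilon}]\,.$$
Only finitely many modes are involved, so $N$ is then good for all nearby configurations. Since $\delta\to0$, the theorem follows from the claim.

We use only the modes $\nu_i=qp_ij_i$ with $j_i>0$ and $n=|j|^2\equiv3\pmod8$. All the $j_i$ are then odd, so the three sines equal $\pm1$. With $M=\pi q^2$,
$$
\omega_\nu^2=M^2(n+\delta j_3^2)\,,\qquad c_\nu^2\asymp J_0\Big(r_0M\sqrt{n-j_3^2}\,\Big)^2\,.
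$$
The condition $\omega_\nu\in[\omega,\omega+\sigma/4]$ reads $n+\delta j_3^2\in[Y,Y+\eta]$, where $Y=\omega^2/M^2$ and $\eta\asymp\omega\sigma$. Put $D=\delta Y$ and $d=\eta/D$. Then
$$
D\ge cN^\varepsilon\,,\qquad cN^{-15\varepsilon}\le d\le CN^{-7\varepsilon}\,.
$$

There are $\asymp D$ integers $n\equiv3\pmod 8$ in $[Y-D/2,Y-D/4]$, and all of them exceed $N$. For each one the condition says that $j_3$ lies in an interval $\mathcal J$, of length $\asymp d\sqrt n$, on which $1/5\le j_3^2/n\le3/5$. This defines a spherical zone of area $\asymp d$, which is much larger than $n^{-\eta_0}$. So the zone contains at least $|\mathcal J|N^{-o(1)}$ lattice points with positive coordinates.

Next we discard the points near a zero of $J_0$. The phase $\varphi(x)=r_0M\sqrt{n-x^2}$ satisfies $|\varphi''|\asymp n^{-1/2}$ on $\mathcal J$, and $|\mathcal J|\ge n^{1/3}$. Van der Corput's estimate gives, for integers $l\ge1$,
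$$
\Big|\sum_{x\in\mathcal J\cap\ZE}e^{2il\varphi(x)}\Big|\le C\big(|\mathcal J|\,l^{1/2}n^{-1/4}+l^{-1/2}n^{1/4}\big)\,.
$$
By the Erd\H os-Tur\'an inequality the values of $\varphi$ modulo $\pi$ have discrepancy $O(n^{-1/12})$. Hence only $O(|\mathcal J|N^{-\varepsilon/10})$ values of $j_3$ satisfy $|\cos(\varphi(j_3)-\pi/4)|\le N^{-\varepsilon/10}$. By the divisor bound each of them carries at most $N^{o(1)}$ lattice points.

Thus at least half of the points remain. For these, the asymptotics of $J_0$ gives $c_\nu^2\ge cN^{-\varepsilon/5}/\omega$. Summing over $n$, we obtain at least
$$
D\cdot d\,\omega\cdot N^{-\varepsilon/5-o(1)}\omega^{-2}=\sigma N^{-\varepsilon/5-o(1)}\,,
$$
which proves the claim.
\end{proof}

\section{Incoming and outgoing waves}

From now on the configuration is nondegenerate and $N\to\infty$ through good values. Fix $S\ge1$ and put
$$
T=N^{1+\varepsilon}\,,\qquad m=\lceil T\log N\rceil\,,\qquad T'=T+2S\,,\qquad J=[0,T']\,.
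$$
Over the interval $J$ the nonlinear flow may amplify an error by a factor $e^{CT}$. The choice of $m$ ensures that $e^{-m}e^{CT}=O(N^{-\infty})$ for every $C$.

Let $\EE\subset\HH$ be spanned by the vectors $(e_n,0,0)$ and $(0,0,e_n)$ with $\omega_n\le N^2$. The first lemma says that any signal with frequencies near $N$ is, during the whole of $J$, the trace of a free wave.

\begin{lemma}\label{control}
There is a linear map $\sH:L^2(\RE;\RE)\to\EE$ with $\|\sH\|\le N$ such that
$$
\|f_{\sH g}-g\|_{L^2(J)}\le Ne^{-m}\|g\|_2+\|g^{\rm out}\|_2\,.
$$
Here $g^{\rm out}$ is the part of $g$ with frequencies $|\omega|\notin[N^{1-3\varepsilon},N^{1+3\varepsilon}]$. If $\hat g$ is supported in $N\le|\omega|\le2N$, then $\|\sH g\|^2\le CN^{1+\varepsilon/2}\|g\|_2^2$.
\end{lemma}

\begin{proof}
Let $\sT:\EE\to L^2(J)$ be the map $h\mapsto f_h$. For real $p\in L^2(J)$,
$$
\|\sT^*p\|^2=\sum_{\omega_n\le N^2}c_n^2\,\omega_n^{-2}|\hat p(\omega_n)|^2\,.
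$$
Consider a block $\{a\le|\omega|<2a\}$, with $a\in2^{\ZE}N$, which meets $[N^{1-3\varepsilon},N^{1+3\varepsilon}]$. Let $\Pi_a$ be the corresponding Fourier projection.

Let $M_a$ be the convolution of the indicator function of $\{3a/4\le|\omega|\le3a\}$ with the probability density proportional to
$$\Big(\frac{\sin(\omega T/2m)}{\omega T/2m}\Big)^{2m}\,.$$
Since $m/T=O(\log N)$, this density has mass at most $e^{-m}$ outside $[-a/4,a/4]$. Thus $0\le M_a\le1$, $M_a\ge1/2$ on the block, and $M_a\le e^{-m}$ outside $\{a/2\le|\omega|\le4a\}$. The function $u=\hat pM_a$ has exponential type at most $3T$, so $\|u'\|_2\le3T\|u\|_2$.

Partition $\RE$ into intervals $\mathcal I$ of length $\sigma$, and choose a probability measure $\pi_{\mathcal I}$ on each. The oscillation of $u$ on $\mathcal I$ is at most $\int_{\mathcal I}|u'|$. Hence
$$
\Big(\sigma\sum_{\mathcal I}\int|u|^2d\pi_{\mathcal I}\Big)^{1/2}\ge\|u\|_2-\sigma\|u'\|_2\ge\frac12\|u\|_2\,.
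$$
If $\mathcal I$ meets $\{a/2\le|\omega|\le4a\}$, let $\pi_{\mathcal I}$ have masses proportional to $c_n^2/\omega_n$ at the points $\pm\omega_n\in\mathcal I$. Otherwise let it be uniform. By (\ref{good}),
$$
\|\Pi_ap\|_2^2\le CaN^{\varepsilon/2}\|\sT^*p\|^2+Ce^{-2m}\|p\|_2^2\,.
$$
By Douglas' factorization lemma \cite{Do} there is an operator $\sH_a$ with $\|\sH_a\|^2\le CaN^{\varepsilon/2}$ and $\|1_J\Pi_a-\sT\sH_a\|\le Ce^{-m}$. We take $\sH=\sum_a\sH_a\Pi_a$, a sum of $O(\log N)$ terms.
\end{proof}

Let $\kappa$ be a real function with $\hat\kappa\in C_c^\infty(\{1<|\omega|<2\})$, and let $\chi\in C_c^\infty(-1,1)$ equal one near zero. We define the wave packets
\begin{equation}\label{packet}
k^0(t)=N^{1/2}\kappa(Nt)\,,\qquad k=\chi k^0\,.
\end{equation}
The next lemma provides an incoming and an outgoing version of $k$.

\begin{lemma}\label{filter}
There are real functions $k^+$ and $k^-$, supported in $[-1,\infty)$ and $(-\infty,1]$ respectively, such that
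$$
\|k^\pm-k\|_2=O(N^{-\infty})\,,\qquad\|(k^\pm)^{\rm out}\|_2\le Ce^{-m}\,.
$$
\end{lemma}

\begin{proof}
Fix an integer $r\ge1/\varepsilon$. Let $p$ be the Butterworth polynomial, that is, the real polynomial with roots in the left half-plane such that $p(0)=1$ and $|p(i\omega)|^2=1+\omega^{2r}$. Put
$$
\mathsf O(s)=\big(p(N^{1-2\varepsilon}/s)\;p(s/N^{1+2\varepsilon})\big)^{-m}\,.
$$
This function is holomorphic and bounded by one in the right half-plane. Hence the Fourier multiplier $\mathsf O(i\omega)$ is a real, causal contraction. For $|\omega|\notin[N^{1-3\varepsilon},N^{1+3\varepsilon}]$ its modulus is at most $N^{-m}$.

For $N\le|\omega|\le2N$ we have $|1/\mathsf O(i\omega)|\le(1+CN^{-4})^m\le2$. On the same set, Cauchy's estimates bound the derivative of order $j\ge1$ of $\log\mathsf O(i\omega)$ by
$$C_j\,m\,N^{-2\varepsilon-j}\le C_j'N^{-j\varepsilon/2}\,.$$
Define $g$ by $\hat g=\hat k^0/\mathsf O(i\omega)$. Then $\|t^jg\|_2\le C_jN^{-j\varepsilon/2}$ for all $j$, so $\|(1-\chi)g\|_2=O(N^{-\infty})$.

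Let $k^+$ be the image of $\chi g$ under the multiplier. It differs from $k^0$, and hence from $k$, by $O(N^{-\infty})$, and it has the other required properties. The function $k^-$ is obtained by time reflection.
\end{proof}

In the rest of the paper $F$ is a bounded eigenfunction of the flow,
$$
F\circ\Phi_t=e^{i\lambda t}F\,,\qquad\lambda\in\RE\,,\qquad|F|\le1\,.
$$
The following estimate is the main technical point. We write $\id$ for the function $y\mapsto y$.

\begin{theorem}\label{almost}
For all large good $N$ and every test functional $\Psi$ on $[-S,S]$,
$$
\big|\E[F\,\D_{k,\id}\Psi]\big|^2\le C\left(N^{-1-\varepsilon/2}\,\E|\Psi|^2+N^{-2-\varepsilon}\,\E\|\nabla\Psi\|_2^2\right)\,,
$$
with $C$ independent of $N$ and $\Psi$.
\end{theorem}

\begin{proof}
We may take $\Psi$ real. Denote the right hand side by $\mathcal B^2$, allowing $C$ to change. For $\tau\in[S,S+T]$ put
$$
\Psi_\tau=\Psi\circ\Phi_\tau\,,\qquad k_\tau=k(\cdot-\tau)\,,\qquad h_\tau^\pm=\sH\big(k^\pm(\cdot-\tau)\big)\,.
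$$
We write $\mathrm{Av}$ for the operation $T^{-1}\int_S^{S+T}e^{i\lambda\tau}(\cdot)\,d\tau$. By invariance of $\mu$,
\begin{equation}\label{av}
\E[F\,\D_{k,\id}\Psi]=\E\Big[F\,\mathrm{Av}\Big(\la\nabla\Psi_\tau,(G-G^*)k_\tau\ra+\Psi_\tau\int y\,k_\tau'\Big)\Big]\,.
\end{equation}

\noindent 1. {\it The incoming part.} We claim that
$$
\mathcal M^+:=\mathrm{Av}\big(X(h_\tau^+)\Psi_\tau-\la\nabla\Psi_\tau,Gk_\tau\ra\big)
$$
satisfies $\E|\mathcal M^+|^2\le\mathcal B^2$.

Since $w\perp\EE$, under $\mu$ the component of $X$ in $\EE$ is a standard Gaussian vector, independent of the rest. For a vector field $u$ with values in $\EE$, let $\delta u=\la X,u\ra-\mathrm{div}_\EE\,u$. Two Gaussian integrations by parts give
\begin{equation}\label{iso}
\E|\delta u|^2=\E\|u\|^2+\E\,\mathrm{tr}\big(\nabla_\EE u\,\nabla_\EE\bar u\big)\,.
\end{equation}
We apply this to $u=\mathrm{Av}(\Psi_\tau h_\tau^+)$.

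For the first term, replace $k^+$ by $k^0$, at a cost $O(N^{-\infty})\E\Psi^2$. Then $Tu$ becomes the image under $\sH$ of a convolution with $k^0$, and $\|k^0\|_1=CN^{-1/2}$. By Lemma \ref{control} and Young's inequality,
$$
\E\|u\|^2\le CT^{-2}\,N^{1+\varepsilon/2}\,N^{-1}\,T\,\E\Psi^2\le\mathcal B^2\,.
$$

The second term of (\ref{iso}) is at most $T^{-2}\iint\E|d(\tau,\tau')\,d(\tau',\tau)|\,d\tau\,d\tau'$, where $d(\tau,\tau')$ is the derivative of $\Psi_\tau$ in the direction $h_{\tau'}^+$. By Theorem \ref{linear}, shifting $X$ by $h\in\EE$ shifts $\xi$ on $J$ by $G_0f_h$. By (\ref{volterra}) the derivative of $y$ on $J$ in that direction is $Gf_h$. Lemmas \ref{control} and \ref{filter}, with $\|G\|\le Ce^{CT}$, therefore give
$$
d(\tau,\tau')=\big\la\nabla\Psi_\tau,G\,k^+(\cdot-\tau')\big\ra+O(Ne^{-m+CT})\|\nabla\Psi_\tau\|_2\,.
$$

If $\tau'>\tau+S+1$ the scalar product vanishes, because $G$ is retarded. The other factor $d(\tau',\tau)$ is at most $Ce^{CT}\|\nabla\Psi_{\tau'}\|_2$. So the region $|\tau-\tau'|>S+1$ contributes $O(N^{-\infty})\E\|\nabla\Psi\|_2^2$.

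If $|\tau-\tau'|\le S+1$, the scalar product involves $G$ only on an interval of bounded length. Hence
\begin{equation}\label{near}
d(\tau,\tau')=\la G^*\nabla\Psi_\tau,k_{\tau'}\ra+O(N^{-\infty})\|\nabla\Psi_\tau\|_2\,.
\end{equation}
By Young's inequality the integral of $d(\tau,\tau')^2$ over these $\tau'$ is at most $CN^{-1}\|\nabla\Psi_\tau\|_2^2$. This region thus contributes at most $C(NT)^{-1}\E\|\nabla\Psi\|_2^2\le\mathcal B^2$.

Finally, (\ref{near}) with $\tau'=\tau$ shows that $\delta u$ and $\mathcal M^+$ differ by a negligible amount. The claim follows.

\smallskip\noindent 2. {\it The outgoing part.} Apply the same argument to the state $X_{T'}$ with its velocities reversed. This state has law $\mu$, and its path is $y(T'-t)$. The reflection exchanges $G$ with $G^*$ and makes $k^-$ causal. Therefore
$$
\mathcal M^-:=\mathrm{Av}\big(X_{T'}(h_\tau^-(T'))\Psi_\tau-\la\nabla\Psi_\tau,G^*k_\tau\ra\big)
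$$
also satisfies $\E|\mathcal M^-|^2\le\mathcal B^2$.

\smallskip\noindent 3. {\it The difference.} We have $\|h_\tau^+-h_\tau^-\|=O(N^{-\infty})$. The function $f_{h_\tau^-}-k_\tau$ is $O(N^{-\infty})$ in $L^2(J)$ and $N^{O(1)}$ in $H^3(J)$. By interpolation it is $O(N^{-\infty})$ in $C^1(J)$. So (\ref{flux}) gives
$$
X_{T'}(h_\tau^-(T'))-X(h_\tau^+)=\int y\,k_\tau'+O(N^{-\infty})\qquad\text{in }L^2(\mu)\,,
$$
uniformly in $\tau$. Hence the average in (\ref{av}) equals $\mathcal M^--\mathcal M^+$, up to an error of size $O(N^{-\infty})(\E\Psi^2)^{1/2}$ in $L^1(\mu)$.
\end{proof}

\section{Brackets of high frequency observables}

Choose $\kappa_1$ as in (\ref{packet}) with $\|\kappa_1\|_2=1$. Let $\kappa_2$ be its Hilbert transform, $\hat\kappa_2=-i\,\mathrm{sgn}(\omega)\hat\kappa_1$. We use the corresponding packets $k_1,k_2$ as $a_1,a_2$ in Lemma \ref{jacobi}, and we put $\ell=\log N$. The interval $I$ is fixed and contains all the supports involved. By Lemma \ref{symbol}, the number $B^0:=\la k_2^t,P_0k_1^t\ra$ satisfies
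$$
\ell^2B^0\to\pi\,.
$$
It depends neither on $t$ nor on $y$.

\begin{lemma}\label{ope}
Let $y\in L^2(I)$ and $z\in L^\infty(I)$. For almost every $t$ the following limits hold.

\noindent 1. For admissible $\psi_1,\psi_2$ and $\psi=\psi_1'\psi_2'$,
$$
\ell^2B_t\to\pi\,\psi(y(t))\,,\qquad\ell^2\partial_zB_t\to\pi\,\psi'(y(t))z(t)\,.
$$
2. For $\psi_1=\psi_2=\id$,
$$
\ell^3(B_t-B^0)\to-2\pi W''(y(t))\,,\qquad\ell^3\partial_zB_t\to-2\pi W'''(y(t))z(t)\,.
$$
The left hand sides are bounded uniformly in $N$, $t$ and $y$, for $z$ in a bounded subset of $L^\infty(I)$.
\end{lemma}

\begin{proof}
We omit the superscript $t$, and error terms for functions are measured in $L^2(I)$. Every function to which $G_0$ or $P_0$ is applied below has $L^1$ norm $O(N^{-1/2})$. For such functions, (\ref{G0}) and (\ref{P0}) with $\Lambda=N^{1/2}$ give
\begin{equation}\label{conc}
\begin{aligned}
\|G_0u\|_2&\le C\ell^{-1}\|u\|_2+O(N^{-1/4})\,,\\
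|\la u,P_0v\ra|&\le C\ell^{-2}\|u\|_2\|v\|_2+O(N^{-1/2})\,.
\end{aligned}
\end{equation}
In particular, if $\|u\|_2\le C$, then $Gu=O(\ell^{-1})$ and $\sR u=u-bGu=u+O(\ell^{-1})$.

For any $f\in L^\infty(I)$ we have $fk_j=f(t)k_j+o(1)$ at every Lebesgue point $t$ of $f$. Put $b_1=W'''(y)z$. By (\ref{P}),
$$
B_t=\big\la\sR(\psi_2'(y)k_2),P_0\sR(\psi_1'(y)k_1)\big\ra\,,\qquad\partial_z\sR=-\sR\,b_1G\,.
$$
Part 1 now follows from (\ref{conc}) and
\begin{align*}
\sR(\psi_j'(y)k_j)&=\psi_j'(y(t))\,k_j+o(1)\,,\\
\partial_z\big(\sR(\psi_j'(y)k_j)\big)&=\psi_j''(y(t))z(t)\,k_j+o(1)\,.
\end{align*}

For part 2, Lemma \ref{symbol} gives $G_0k_j=\ell^{-1}k_j+O(\ell^{-2})$. Since $\sR k_j-k_j=O(\ell^{-1})$, (\ref{conc}) shows that $Gk_j=G_0\sR k_j$ has the same expansion. Therefore
$$
\sR k_j=\Big(1-\frac{b(t)}\ell\Big)k_j+o(\ell^{-1})\,,\qquad
\partial_z\sR k_j=-\frac{b_1(t)}\ell\,k_j+o(\ell^{-1})\,.
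$$
Inserting these into $B_t$ gives the limits. The same computations, with each $o(\cdot)$ replaced by $O(\cdot)$, hold for every $t$ and give the uniform bounds.
\end{proof}

Let $\A$ be the space of complex admissible functions $\psi$ such that
$$
\E[F\,\D_{\vartheta,\psi}\Psi]=0
$$
for all $\vartheta\in C_c^\infty(\RE)$ and all test functionals $\Psi$. It suffices to check this for cylindrical $\Psi$. Indeed, finite rank projections, cutoffs and mollification approximate $\Psi$ and $\nabla\Psi$ pointwise, with a common polynomial bound.

\begin{theorem}\label{algebra}
Suppose that $V$ is not quadratic. If $V''$ is not periodic, then $\A\supset C_c^\infty(\RE)$. If $V''$ is periodic, then there is $\eta>0$ such that $W$ has period $2\pi/\eta$ and $\A$ contains all smooth functions of that period.
\end{theorem}

\begin{proof}
Let $\psi_1,\psi_2\in\A\cup\{\id\}$ and let $Z$ be cylindrical. We have $\|k_j'\|_1\le CN^{1/2}$ and $\|k_j'\|_2\le CN$. Hence the functional $\Psi=\D_2^tZ$ satisfies
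$$
\E|\Psi|^2\le CN\,,\qquad\E\|\nabla\Psi\|_2^2\le CN^2\,.
$$
If $\psi_1\in\A$, then $\E[F\,\D_1^t\D_2^tZ]=0$. If $\psi_1=\id$, this expectation is $O(N^{-\varepsilon/4})$, locally uniformly in $t$, by Theorem \ref{almost} and a time translation. The same holds with the indices exchanged.

Multiply (\ref{comm}) by $\ell^2F$, or by $\ell^3F$ when $\psi_1=\psi_2=\id$, and take expectations. The left hand side tends to zero. On the right hand side $B^0$ may be subtracted from $B_t$, because $\int\vartheta'=0$. By (\ref{D}) and $P^*=-P$,
$$
\D_{\vartheta,\psi}Z=\int\big(\vartheta'\,Z\,\psi(y)-\vartheta\,\psi'(y)\,z\big)\,dt\,.
$$
So Lemma \ref{ope} and dominated convergence give
\begin{equation}\label{rules}
W''\in\A\,,\qquad\qquad\psi_1,\psi_2\in\A\cup\{\id\}\ \Longrightarrow\ \psi_1'\psi_2'\in\A\,.
\end{equation}
In particular all the derivatives of $W''$ belong to $\A$.

For fixed $\vartheta$ and $\Psi$, the functional $\mathcal L(\psi)=\E[F\,\D_{\vartheta,\psi}\Psi]$ has the form $\int\psi\,dm_0+\int\psi'\,dm_1$, with finite complex measures $m_0,m_1$. By (\ref{V}) the function $c\mapsto\mathcal L(W''(\cdot+c))$ is holomorphic in a strip. All its derivatives vanish at zero, so it vanishes identically.

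Let $g$ be a Gaussian and put $l(r)=\mathcal L(g(\cdot-r))$. Then $l\in L^1(\RE)$ and $\int W''(r+c)\,l(r)\,dr=0$ for all real $c$. By Wiener's theorem (\cite{Ru}, chapter 9),
$$\int e^{i\eta r}l(r)\,dr=\hat g(\eta)\,\mathcal L(e^{i\eta\cdot})$$
vanishes for every $\eta$ in the support of the Fourier transform of $W''$.

Thus the closed set $\Sigma=\{\eta:e^{i\eta\cdot}\in\A\}$ contains that support. The support is symmetric and is not contained in $\{0\}$, since $W''$ is real, bounded and nonconstant. Clearly $0\in\Sigma$, and by (\ref{rules}) $\Sigma$ is closed under addition. Hence $\Sigma$ contains the closed group generated by the support.

This group is $\RE$ if $W''$ is not periodic. Otherwise it is $\eta\ZE$ for some $\eta>0$; then $W''$, and so the bounded function $W$, has period $2\pi/\eta$. We conclude by Fourier integrals in the first case and by Fourier series in the second.
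\end{proof}

\section{Ergodicity}

The paths of $\xi$ are very rough. They can nevertheless be recovered from their values modulo a period. The reason is the fact, familiar from Brezis and Nirenberg \cite{BN}, that an integer valued function of vanishing mean oscillation is constant.

\begin{lemma}\label{vmo}
Let $\eta>0$ and let $\Gamma\subset\HH$ be the additive group generated by the vectors $\eta(U_tw-w)$, $t\in\RE$. Then the functions $e^{iX(v)}$, $v\in\Gamma$, span a dense subspace of $L^2(\mu_0)$.
\end{lemma}

\begin{proof}
The span is an algebra of bounded functions, closed under conjugation. So it suffices to show that it generates the whole $\sigma$-algebra, up to null sets. Let $X,X'$ have law $\mu_0$ and be conditionally independent copies over the $\sigma$-algebra it generates. We must prove that $X=X'$. By Fubini's theorem, almost surely $\xi-\xi'$ takes its values, for almost every $t$, in one coset of $(2\pi/\eta)\ZE$.

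For an interval $I'\subset[-S,S]$ of length $\delta$, let $\mathrm{osc}_{I'}\xi$ be the root mean square deviation of $\xi$ from its average on $I'$. Since $K$ is continuous, $\E_0\,\mathrm{osc}_{I'}\xi\to0$ as $\delta\to0$.

This seminorm is the supremum of $\la g,\xi\ra$ over the functions $g$ supported in $I'$ with $\int g=0$ and $\|g\|_2=\delta^{-1/2}$. Let $p$ be the primitive of $g$ supported in $I'$. Then $\|p\|_2\le\delta^{1/2}$, $\|p\|_1\le\delta$ and $\|g\|_1\le1$. By (\ref{P0}) with $\Lambda=\delta^{-1/2}$,
$$
\E_0\la g,\xi\ra^2=\la g,K*g\ra=-\la g,P_0p\ra\le C/\log^2\delta\,.
$$
By Gaussian concentration, for each $r>0$ and small $\delta$,
$$\mu_0(\mathrm{osc}_{I'}\xi>r)\le e^{-cr^2\log^2\delta}\,.$$
The Borel-Cantelli lemma now applies. Almost surely, the oscillations of $\xi$ and $\xi'$ on the intervals $[j2^{-n},(j+2)2^{-n}]\subset[-S,S]$ tend to zero as $n\to\infty$, uniformly in $j$.

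For large $n$ the function $\xi-\xi'$ therefore takes a single value on more than three quarters of each such interval. Consecutive intervals overlap by half, so this value does not depend on $j$, and hence not on $n$ either. By Lebesgue's density theorem, and since $S$ is arbitrary, $\xi-\xi'$ is constant almost everywhere.

Thus $X(h)=X'(h)$ for all $h=\int g(t)U_{-t}w\,dt$ with $g\in C_c^\infty(\RE)$ and $\int g=0$. If $h'$ is orthogonal to all these vectors, then $\la w,U_th'\ra$ is constant. The constant is zero because $\ker A=\{0\}$, so $h'=0$ by Theorem \ref{linear}. Hence $X=X'$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let the configuration be nondegenerate and have arbitrarily large good $N$; by Theorem \ref{generic} this holds on a dense $G_\delta$ set. Let $V$ satisfy (\ref{V}) and let $\beta>0$. The following are equivalent:

\noindent 1. $V$ is not a quadratic polynomial;

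\noindent 2. the flow of (\ref{model}) is ergodic for $\mu_\beta$;

\noindent 3. the flow of (\ref{model}) is weakly mixing for $\mu_\beta$.
\end{theorem}

\begin{proof}
Clearly 3 implies 2. If $V$ is quadratic, the energy of each normal mode is conserved, so 2 implies 1.

Assume 1. We must show that every eigenfunction $F$ is constant. Since $|F|$ is invariant, we may truncate and suppose $|F|\le1$.

Let $h=\int g(t)U_{-t}w\,dt$ with $g\in C_c^\infty(0,\infty)$. These vectors lie in $D(A)$. By Theorem \ref{linear} they form a dense subspace, and this subspace is invariant under $U_t$ for $t\le0$. On an interval $I=[0,S]$ containing the support of $g$, (\ref{volterra}) gives $X(h)=\la g,y+G_0W'(y)\ra$. So $\Theta=e^{iX(h)}$ is a test functional.

Let $\psi\in\A$. In the identity $\E[F\,\D_{\vartheta,\psi}\Theta]=0$ we let $\vartheta\ge0$ run through an approximate identity supported in $(0,\delta)$, with $\delta\to0$.

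For the first term of (\ref{D}) put $f=\vartheta\psi'(y)$. Then
$$
\la\nabla\Theta,Pf\ra=i\Theta\big(\la g,G_0f\ra-\la g,(1+G_0b)G^*f\ra\big)\,.
$$
The function $G^*f$ is supported in $[0,\delta]$, and its $L^1$ norm is at most $C\|K'\|_{L^1(0,\delta)}$, which tends to zero. Moreover $t\mapsto y(t)$ is continuous in $L^2(\mu)$, and $(G_0^*g)(0)=-\int gK'=\la w,Ah\ra$. So the first term tends in $L^1(\mu)$ to $i\Theta\,\psi'(y(0))\la w,Ah\ra$.

For the second term we use
$$
\E[F\,\Theta\,\psi(y(t))]=e^{-i\lambda t}\,\E[F\,\psi(y(0))\,\Theta\circ\Phi_{-t}]\,.
$$
By (\ref{flow}) this is a $C^1$ function of $t$, since
$$\partial_tX_t(h)=-X_t(Ah)-W'(y(t))\la w,Ah\ra\,.$$
Its integral against $\vartheta'$ tends to minus its derivative at zero.

Adding the two limits, and evaluating $\psi$, $\psi'$ and $W'$ at $y(0)=X(w)$, we obtain
\begin{equation}\label{kms}
\E\Big[F\,e^{iX(h)}\Big((\lambda-X(Ah))\,\psi+(\psi'-W'\psi)\la w,Ah\ra\Big)\Big]=0\,.
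\end{equation}

In the periodic case let $\eta$ be as in Theorem \ref{algebra}; otherwise let $\eta=1$. For $a\in\{0,\eta\}$ we take $\psi(y)=e^{W(y)+iay}$ in (\ref{kms}). In the nonperiodic case we first insert a cutoff $\chi(y/n)$ and then let $n\to\infty$. The factor $e^W$ turns $\mu$ into $\mu_0$, and we get
$$
\E_0\Big[F\,e^{iX(h+aw)}\big(\lambda-X(Ah)+ia\la w,Ah\ra\big)\Big]=0\,.
$$
Consider the $C^1$ function
$$
\mathcal S(v):=e^{\|v\|^2/2}\,\E_0\big[F\,e^{iX(v)}\big]\,,\qquad v\in\HH\,.
$$
The last identity says that the derivative of $\mathcal S$ at $h+aw$ in the direction $Ah$ equals $i\lambda\mathcal S(h+aw)$. Integrating along $U_th$ gives
\begin{equation}\label{S}
\mathcal S(U_th+aw)=e^{i\lambda t}\,\mathcal S(h+aw)
\end{equation}
for $t\le0$. By density (\ref{S}) holds for all $h\in\HH$. Replacing $h$ by $U_{-t}h$ shows that it holds for all $t$.

Comparing the cases $a=0$ and $a=\eta$, we find
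$$
\mathcal S(h+\eta U_{-t}w)=e^{-i\lambda t}\mathcal S(U_th+\eta w)=\mathcal S(h+\eta w)\,.
$$
Thus every vector of the group $\Gamma$ is a period of $\mathcal S$, and $\mathcal S(v)=\mathcal S(0)$ for $v\in\Gamma$. This means that $F-\E_0F$ is orthogonal in $L^2(\mu_0)$ to all the functions $e^{iX(v)}$, $v\in\Gamma$. By Lemma \ref{vmo}, $F$ is constant.
\end{proof}

\begin{remark}
Under the equivalent conditions of the theorem, Birkhoff's theorem gives the Rayleigh-Jeans law along almost every single trajectory:
$$
\lim_{T\to\infty}\frac1T\int_0^T\dot\phi_n(t)^2\,dt=\frac1\beta\qquad\text{for every mode }n\,.
$$
Weak mixing gives return to equilibrium. Let the initial distribution be absolutely continuous with respect to $\mu_\beta$; for instance, finitely many modes may be prepared with an arbitrary density. Then the expectation of every bounded observable converges to its Gibbs value as $t\to\infty$ outside a set of times of density zero. There is no energy surface to condition on, since $H=\infty$ almost surely.
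\end{remark}

\begin{remark}
Some condition on the configuration is necessary. If it is degenerate, as for a cube, there are eigenfunctions of $\Delta$ annihilated by $\rho$. Their energies are conserved for every $V$; these are the radiationless motions discussed in \cite{BNP}.

Our genericity is in the sense of Baire. We do not prove the result for almost every box, and we do not prove strong mixing. The logarithmic impedance of the ring is used in an essential way in Lemma \ref{ope}. The argument therefore does not cover a finite string or a point scatterer, and it does not settle the conjecture of McKean and Vaninsky on the circle.
\end{remark}

\end{document}
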